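# Curve operators in TQFT as global Toeplitz operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** The first two asymptotic terms of the matrix coefficients of $\mathrm{SU}_2$ curve operators were computed by Detcherry, for colorings that stay inside the moment polytope. We replace this local statement by a global one. When the moduli space of flat connections is smooth (generic weights, or the coprime case), we show in every genus that curve operators are Berezin–Toeplitz operators on it. The expansion holds to all orders and in operator norm, and the principal symbols are the trace functions. For an arbitrary surface, closed surfaces included, and arbitrary colors, curve operators are restrictions of Toeplitz operators on a single compact Kähler manifold. The main tool is a uniqueness theorem for quantizations of compact symplectic manifolds.

## Introduction

The quantum field theory predicted by Witten [W], and constructed in [RT] and [BHMV], assigns a Hilbert space $V_r(\Sigma)$ to a marked surface and a Hermitian operator $T_r^\gamma$ to each multicurve. One expects $V_r(\Sigma)$ to quantize the moduli space $M$ of flat $\mathrm{SU}_2$-connections, and $T^\gamma_r$ to quantize the trace function $f_\gamma$.

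A pants decomposition gives a basis $(\varphi_c)$ of $V_r(\Sigma)$, and action-angle coordinates $(\tau,\theta)$ on an open part of $M$. Extending work of Marché and Paul [MP], Detcherry [D12] showed that the matrix coefficients of $T_r^\gamma$ are, up to explicit signs, the Fourier coefficients of
$$f_\gamma+\frac{1}{2ir}\sum_e\frac{\partial^2f_\gamma}{\partial\tau_e\partial\theta_e}+o(1/r).$$
This holds when $c/r$ remains in a compact subset of the *interior* of the moment polytope. It was intended as a step towards a Toeplitz description of curve operators on all surfaces.

Such a description is known for the torus [CM], and for the punctured torus and the four-holed sphere [MP] (see [P] for singular weights). In higher genus, [D14] gives a local Toeplitz structure over the interior of the polytope, with no control of the symbols at the boundary. In the coprime case, Andersen and Gammelgaard [AG] report a theorem of Andersen giving the leading order, and conjecture a full expansion.

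We prove that for generic weights, and in the coprime case, there are unitary maps $U_r:V_r(\Sigma)\to H^0(M,L_r)$ such that, for every $\gamma$,
$$U_rT_r^\gamma U_r^*=\Pi_r\Big(f_\gamma+\frac{\sigma_1^\gamma}{r}+\frac{\sigma^\gamma_2}{r^2}+\cdots\Big)\Pi_r+O(r^{-\infty}).$$
The $\sigma_j^\gamma$ are smooth on the whole of $M$ and the error is in operator norm, so no coloring is excluded. For colors proportional to $r$, and in the coprime case, $\sigma_1^\gamma=-\frac12\Delta f_\gamma$. We then treat all surfaces and all colors by enlarging the surface. Finally we return to matrix coefficients, and extend their expansion to the boundary faces of the polytope.

The proof does not use fusion formulas. We show that smooth functions of finitely many curve operators form an abstract quantization of $M$, and then that such a quantization is essentially unique. A uniqueness theorem at leading order was proved for $S^2$ and $\mathbb T^2$ by Ioos, Kazhdan and Polterovich [IKP], who conjectured a general one. Our local step uses ladder operators, as they do. Our gluing step is an operator version of the Čech classification of star products [De, F]. The device of adding three traceless points comes from instanton homology, see [H].

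Two things are not proved here. When $M$ is singular, our Toeplitz structure lives on an auxiliary smooth moduli space and not on $M$ itself. Also, we do not compare $U_r$ with the isomorphism coming from conformal field theory, nor our higher symbols with the formal Hitchin connection, both of which enter the conjecture of [AG].

## 1 The Toeplitz structure of curve operators

### 1.1 Background on TQFT and moduli spaces

Let $\Sigma$ be a closed connected oriented surface of genus $g$ with marked points $p_1,\dots,p_n$. Let $\Sigma^\circ$ be their complement and $\mu_i$ a small loop around $p_i$. Colors run from $1$ to $r-1$. We put $\hbar=1/r$ and $A=-e^{i\pi\hbar/2}$, and we usually drop the index $r$. The following facts are standard [BHMV, T94, D12].

**(T1)** The Kauffman algebra $K(\Sigma,A)$ of $\Sigma^\circ$ is free on multicurves and acts on $V_r(\Sigma,\hat c)$, where $\hat c$ colors the marked points. A multicurve with $s$ components acts by a Hermitian operator of norm at most $2^s$. Moreover $T^{\mu_i}=-2\cos(\pi\hat c_i/r)$.

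**(T2)** The theory is unitary. Mapping classes act by unitary operators, and reflecting a tangle gives the adjoint operator up to sign. Cutting along curves gives an orthogonal sum over their colorings.

**(T3)** A pants decomposition with interior curves $(C_e)_{e\in E}$ gives an orthonormal basis $(\varphi_c)$ indexed by admissible colorings, with $T^{C_e}\varphi_c=-2\cos(\pi c_e/r)\varphi_c$. The coefficient $\langle T^\gamma\varphi_c,\varphi_{c+k}\rangle$ vanishes unless $|k_e|\le\sharp(\gamma\cap C_e)$ for all $e$.

**(T4)** The algebra $\mathcal O=K(\Sigma,-1)$ is the coordinate ring of the $\mathrm{SL}_2(\mathbb C)$-character variety $X$ of $\pi_1\Sigma^\circ$ [Bu, PS]. A knot in the class $a$ corresponds to $f_a=-\mathrm{tr}\,\rho(a)$. The limit of $\frac i\hbar[\cdot,\cdot]$ is a multiple of Goldman's bracket [G, T91]. We normalize the bracket, and the symplectic form $\omega$, by this limit.

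Let $M=\mathcal M(\Sigma,t)$ be the space of conjugacy classes of representations into $\mathrm{SU}_2$ with $\mathrm{tr}\,\rho(\mu_i)=2\cos\pi t_i$. We let $r$ run through an arithmetic progression $R=r_0+D\mathbb N$. We call the data *regular* in the following two cases.

- **(a) Generic weights.** Here $n\ge1$, $t_i\in\mathbb Q\cap(0,1)$, no sum $\sum\pm t_i$ lies in $2\mathbb Z$, $M\neq\emptyset$, and $d=3g-3+n>0$. The colors are $\hat c_i=rt_i+b_i$ with $b_i$ fixed, and $\sum(\hat c_i-1)$ is even.
- **(b) The coprime case.** Here $g\ge2$, $n=1$, $t_1=1$, $r$ is even, $\hat c_1=r-1$, and $d=3g-3$.

The data are *unshifted* in case (b), and in case (a) when $b=0$. The latter is the regime of [D12].

For regular data all representations in $M$ are irreducible, and $M$ is a compact manifold of dimension $2d$. It is a projective moduli space of stable (parabolic) bundles with fixed determinant [MS, Bi]. After conjugating the complex structure if necessary, $\omega$ is a Kähler form, and $[\omega]/2\pi$ is rational [BR]. The variety $M$ is connected and unirational, since after a twist all its bundles are extensions of one fixed line bundle by another. It is therefore simply connected [Se], and $h^{2,0}(M)=0$.

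The functions $h_e=\frac1\pi\arccos(\frac12\mathrm{tr}\,\rho(C_e))$ map $M$ onto a polytope $\mathcal U$, and generate Goldman's twist flows, of period $2\pi$. Over the interior of $\mathcal U$ the fibres are tori $\mathbb R^E/\Lambda$. The lattice $\Lambda$ is spanned by the vectors $2\pi u_e$ and, for each pair of pants, by $\pi$ times the sum of the basis vectors $u_e$ of its boundary curves. The parity conditions on colorings define a coset of $\{k: k\cdot\Lambda\subset2\pi\mathbb Z\}$. In case (b) one first eliminates one edge through $\tau'=1-\tau$. Counting lattice points gives the classical relation [JW]
$$\dim V_r(\Sigma,\hat c)\sim(2\pi\hbar)^{-d}\int_M\frac{\omega^d}{d!}.\tag{1}$$

### 1.2 Quantizations of a symplectic manifold

All operators below are families indexed by $r$. We write $S\equiv S'$ if $\|S-S'\|=O(\hbar^\ell)$ for every $\ell$. We write $S\sim\sum\hbar^jS_j$ if the remainder after $\ell$ terms has norm $O(\hbar^\ell)$ for every $\ell$. Our sign convention is $\{x,y\}=1$ for $\omega=dx\wedge dy$.

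**Definition 1.1.** Let $(M,\omega)$ be compact, connected and symplectic, of dimension $2d>0$. A *quantization* of $M$ is a family of finite-dimensional Hilbert spaces $\mathcal H_r$ and continuous linear maps $Q:C^\infty(M)\to\mathrm{End}(\mathcal H_r)$. We require $Q(f)=O(1)$, $Q(\bar f)=Q(f)^*$, $Q(1)\equiv1$, and the following.

**(Q1)** $Q(f)Q(g)\sim\sum\hbar^jQ(C_j(f,g))$. Here $C_0(f,g)=fg$, the $C_j$ are continuous and bilinear, and $\mathrm{supp}\,C_j(f,g)\subset\mathrm{supp}f\cap\mathrm{supp}\,g$.

**(Q2)** $C_1=\frac1{2i}\{\cdot,\cdot\}$, and there is a closed real $2$-form $\omega_1$ with
$$\tfrac i\hbar[Q(f),Q(g)]=Q\big(\{f,g\}_{\omega+\hbar\omega_1}\big)+O(\hbar^2).$$

**(Q3)** $(2\pi\hbar)^d\,\mathrm{Tr}\,Q(f)\to\int_Mf\,\omega^d/d!$.

Let $\Psi$ be the algebra of families $S\sim\sum\hbar^jQ(f_j)$. Computing $\mathrm{Tr}\,Q(f)^*Q(f)$ from (Q1) and (Q3) gives
$$\liminf\|Q(f)\|>0\quad\text{for }f\ne0.\tag{2}$$
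Hence the *symbol* $\sum\hbar^jf_j$ of $S$ is well defined. We call $f_0$ and $f_1$ the principal and subprincipal symbols. By Borel's lemma every formal series is a symbol. The $C_j$ define an associative product $\star$ on symbols.

The basic example is Berezin–Toeplitz quantization. Let $M$ be Kähler, let $L,L'$ be Hermitian holomorphic line bundles with curvature $i\Theta(L)=D\omega$, and put $L_r=L^k\otimes L'$ for $r=r_0+Dk$. Let $\Pi_r$ be the orthogonal projector onto $H^0(M,L_r)$. For $\omega=i\sum G_{jk}dz_j\wedge d\bar z_k$, let $\Delta=\sum G^{jk}\partial_{z_j}\partial_{\bar z_k}$. By [BMS] and Charles' subprincipal calculus [C06, §1.3], [C14],
$$Q'(f)=\Pi_r\big(f-\tfrac\hbar2\Delta f\big)\Pi_r$$
is a quantization. Its algebra $\Psi'$ is the algebra of Toeplitz operators, and its form $\omega_1'$ is given by
$$r\omega+\omega_1'=i\Theta(L_r)-\tfrac i2\Theta(K_M),\tag{3}$$
where $K_M$ is the canonical bundle.

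### 1.3 Global expansions of curve operators

**Theorem 1.2.** *For regular data there are bundles $L_r=L^k\otimes L'$ as above and, for large $r\in R$, unitary maps $U_r:V_r(\Sigma,\hat c)\to H^0(M,L_r)$ with the following properties.*

*1) For every multicurve $\gamma$ there are $\sigma_j^\gamma\in C^\infty(M)$, with $\sigma_0^\gamma=f_\gamma$, such that for every $\ell$*
$$\Big\|U_rT_r^\gamma U_r^*-\sum_{j<\ell}r^{-j}\,\Pi_r\sigma_j^\gamma\Pi_r\Big\|=O(r^{-\ell}).$$

*2) If the data are unshifted, then $i\Theta(L_r)=r\omega+\frac i2\Theta(K_M)$ and $\sigma_1^\gamma=-\frac12\Delta f_\gamma$. In other words, curve operators have vanishing subprincipal symbol.*

The next statement needs no hypothesis on the weights or on the level. Exclude only the spheres with $n\le1$, which carry no essential curve. Let $\hat\Sigma$ be $\Sigma$ if $n=0$. Otherwise let it be the double of $\Sigma$ minus discs around the marked points. Mark three points on $\hat\Sigma$, in the mirror half if $n>0$, and let $\hat M=\mathcal M(\hat\Sigma,(\frac12,\frac12,\frac12))$. This is a compact Kähler manifold.

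**Theorem 1.3.** *On each class of $r$ modulo $4$ there are bundles $L_r\to\hat M$ and Toeplitz operators $\mathsf T^\gamma$, with principal symbols $f_\gamma$, having the following property. For all large $r$ and **every** coloring $\hat c$ of the marked points of $\Sigma$, there is an isometric embedding $J:V_r(\Sigma,\hat c)\to H^0(\hat M,L_r)$ such that*
$$J\,T_r^\gamma=\mathsf T^\gamma J\quad\text{for all multicurves }\gamma.$$
*In particular $T^\gamma_r$ has a full Toeplitz expansion whose symbols and remainder bounds do not depend on $\hat c$.*

We now come back to matrix coefficients. They depend on the phases of the $\varphi_c$, but their products along closed paths of colorings do not. Over the interior of $\mathcal U$, write $f_\gamma=\sum_k\hat f_\gamma(k,\tau)e^{ik\cdot\theta}$ in coordinates with $\tau=h$ and $\omega=\sum d\tau_e\wedge d\theta_e$. Put $\varphi_c=0$ when $c$ is not admissible.

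**Theorem 1.4.** *Consider case (a) with $b=0$, and fix $\eta>0$. Let $\gamma_1,\dots,\gamma_l$ be multicurves, and let $0=s_0,s_1,\dots,s_l=0$ be points of $\mathbb Z^E$. There are smooth functions $G_j$ on $\mathbb R^E$ such that*
$$\prod_{i=1}^l\langle T_r^{\gamma_i}\varphi_{c+s_{i-1}},\varphi_{c+s_i}\rangle\sim\sum_{j\ge0} r^{-j}G_j(c/r),$$
*uniformly over all admissible $c$ with $c/r\in[\eta,1-\eta]^E$. At interior points of $\mathcal U$ in this box,*
$$G_0+\hbar G_1=\prod_{i=1}^l\hat f_{\gamma_i}\Big(s_i-s_{i-1},\ \tau+\hbar\,\frac{s_{i-1}+s_i}2\Big)+O(\hbar^2).$$

The formula of [D12] says that the $k$-th coefficient is $\pm\hat f_\gamma(k,\tau+\hbar k/2)+o(\hbar)$. So Theorem 1.4 is its phase-independent form, now valid up to the faces where a triangle inequality becomes an equality. The explicit formulas of [DS] give an algebraic approach to the same products.

These results will follow from two independent statements. The first is proved in Section 2, the second in Sections 3 and 4.

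**Proposition 1.5.** *For regular data there is a quantization $Q$ of $M$ on the spaces $V_r(\Sigma,\hat c)$ such that $T^\gamma\in\Psi$, with principal symbol $f_\gamma$. If the data are unshifted, then $\omega_1=0$ and $T^\gamma=Q(f_\gamma)+O(\hbar^2)$.*

**Theorem 1.6.** *Let $Q,Q'$ be two quantizations of $(M,\omega)$, indexed by the same values of $r$.*

*1) The class $[\omega_1'-\omega_1]/2\pi$ is integral.*

*2) Suppose this class vanishes and $H_1(M,\mathbb Z)=0$. Then for large $r$ there are unitary maps $U:\mathcal H_r\to\mathcal H_r'$ such that $U\Psi U^*=\Psi'$, preserving principal symbols. If $\omega_1=\omega_1'$, they can be chosen to preserve subprincipal symbols too.*

## 2 The quantization generated by curve operators

### 2.1 A Weyl calculus

For $f\in\mathcal O$ we define $T^f$ by linearity from the basis of multicurves. Let $\mathcal P$ be the algebra of families having an expansion $\sum\hbar^jT^{f_j}$ with $f_j\in\mathcal O$. Write $S\circ S'=\frac12(SS'+S'S)$.

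Taking mirror images reverses products and changes $A$ into $A^{-1}$, that is, $\hbar$ into $-\hbar$. So symmetrized products of multicurves are even in $\hbar$ and commutators are odd. This gives
$$T^f\circ T^g\in T^{fg}+\hbar^2\mathcal P,\qquad\tfrac i\hbar[T^f,T^g]\in T^{\{f,g\}}+\hbar^2\mathcal P.\tag{4}$$

Choose multicurves whose trace functions $x_1,\dots,x_m$ generate $\mathcal O$. They embed $M$ in $\mathbb R^m$. Put $X_j=T^{x_j}$ and $e(\xi)=e^{i\xi\cdot X}$, and define
$$\mathrm{Op}(F)=\int\hat F(\xi)\,e(\xi)\,d\xi\qquad\text{for }F=\int\hat F(\xi)e^{i\xi\cdot x}d\xi.$$
This is the Weyl calculus of [An]. For complex $\xi$ we have $\|e(\xi)\|\le e^{C|\mathrm{Im}\,\xi|}$, with $C$ independent of $r$. By the Paley–Wiener theorem, $\mathrm{Op}$ is a distribution supported in a fixed ball, bounded uniformly in $r$. It is thus defined on all of $C^\infty(\mathbb R^m)$. It sends real functions to Hermitian operators, and $(\xi\cdot x)^k$ to $(\xi\cdot X)^k$.

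Since such powers span the polynomials, (4) gives
$$\mathrm{Op}(P)\in T^P+\hbar^2\mathcal P\quad\text{for every polynomial }P.\tag{5}$$
By induction, each element of $\mathcal P$ has an expansion $\sum\hbar^j\mathrm{Op}(P_j)$ with polynomial $P_j$.

**Lemma 2.1.** *There are bidifferential operators $B_j$ on $\mathbb R^m$, with $B_0(F,G)=FG$, such that $\mathrm{Op}(F)\mathrm{Op}(G)\sim\sum\hbar^j\mathrm{Op}(B_j(F,G))$.*

**Proof.** Let $\mathcal S$ be the algebra of families $S(\xi,\eta)$ which, for each $\ell$, can be written
$$S=\sum_{j<\ell}\hbar^jT^{p_j(\xi,\eta)}+O\big(\hbar^\ell(1+|\xi|+|\eta|)^{m_\ell}\big),\qquad p_j\in\mathcal O[\xi,\eta].$$
We also allow polynomial dependence on parameters in $[0,1]$, and these may be integrated out. By (4), a commutator with $X_j$ maps $\mathcal S$ into $\hbar\mathcal S$. Taylor's formula and the unitarity of $e(\xi)$ then show that conjugation by $e(s\xi)$ preserves $\mathcal S$ and does not change leading terms.

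Duhamel's formula expresses $(-i\partial)^\alpha e(\xi)$ as an average of products $e(s_0\xi)X_{j_1}e(s_1\xi)\cdots X_{j_k}e(s_k\xi)$ with $\sum s_i=1$. Hence
$$(-i\partial)^\alpha e(\xi)=e(\xi)S_\alpha(\xi),\qquad S_\alpha\in\mathcal S\text{ with leading term }x^\alpha.\tag{6}$$

Next put $\zeta=\xi+\eta$ and $S(s)=e(-s\zeta)e(s\xi)e(s\eta)$. Then
$$\dot S=i\,e(-s\zeta)\big(e(s\xi)(\eta\cdot X)e(-s\xi)-\eta\cdot X\big)e(s\zeta)\,S,$$
and the factor in front of $S$ lies in $\hbar\mathcal S$. Iterating the integral equation, and using $\|S(s)\|=1$, we get $e(\xi)e(\eta)=e(\zeta)S(1)$ with $S(1)\in\mathcal S$ of leading term $1$.

Subtracting leading terms repeatedly by means of (6), we obtain
$$e(\xi)e(\eta)\sim\sum_j\hbar^j\sum_\alpha q_{j\alpha}(\xi,\eta)\,\big((-i\partial)^\alpha e\big)(\xi+\eta).$$
The inner sums are finite, the $q_{j\alpha}$ are polynomials, and the remainders grow polynomially in $(\xi,\eta)$. For compactly supported $F,G$, we integrate against $\hat F(\xi)\hat G(\eta)$. The general case follows because $\mathrm{Op}$ has compact support. ∎

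### 2.2 Principal symbol and the moduli space

Let $I\subset\mathcal O$ be the ideal generated by the functions $f_{\mu_i}+2\cos\pi t_i$ in case (a). In case (b), let it be generated by the functions $f_{a\mu_1}+f_a$ for $a\in\pi_1\Sigma^\circ$.

At an irreducible $\rho$ the variety $X$ is smooth, and the map $H^1(\Sigma^\circ,\mathrm{ad}\rho)\to\bigoplus H^1(\mu_i,\mathrm{ad}\rho)$ is onto. Moreover the $\rho(a)$ span all $2\times2$ matrices. It follows that $I$ cuts out $M$ transversally. More precisely, let $P_1,\dots,P_s$ generate the ideal of real polynomials that map into $I$. Then near each point of $M$, some $m-2d$ of them have independent differentials and define $M$ in $\mathbb R^m$.

**Lemma 2.2.** *For $f\in I$ we have $T^f\in\hbar\mathcal P$. If the data are unshifted, then $T^f\in\hbar^2\mathcal P$.*

**Proof.** By (4) it is enough to treat the generators. Case (a) follows from (T1).

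In case (b), the colors $2$ and $r-1$ fuse to the single color $r-2$, so their double braiding is a scalar. This scalar is $-1$, because $T^{\mu_1}$ is minus the value of the trivial loop. Sliding a strand across $p_1$ therefore changes the sign of the operator. We get knots $\kappa,\kappa'$ in the classes $a$ and $a\mu_1$ with $T^\kappa+T^{\kappa'}=0$, and the same holds for their mirror images. The sum of $\kappa$ and its mirror image is even in $\hbar$, so it acts by an element of $2T^{f_a}+\hbar^2\mathcal P$. Adding the two relations gives the claim. ∎

**Lemma 2.3.** *If $F$ vanishes near $M$, then $\mathrm{Op}(F)\equiv0$.*

**Proof.** We first show that
$$\|T^{f_a}\|\le2+O(\hbar)\tag{7}$$
for every $a\in\pi_1\Sigma^\circ$, simple or not. Create two points of color $2$, push one of them around $a$, and annihilate the pair. This produces a knot $\kappa$ in the class $a$, with $T^\kappa=\cap\,\beta\,\cup$. By (T2), $\beta$ is unitary and $\cap=\pm\cup^*$. Since $\cap\,\cup=-2\cos(\pi/r)$, we get $\|T^\kappa\|\le2$. Finally $T^\kappa=T^{f_a}+O(\hbar)$ by (T4).

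Consider the $C^*$-algebra of bounded families modulo those tending to $0$. The map $f\mapsto T^f$ is a homomorphism from $\mathcal O$ to this algebra, and it kills $I$. A point in the joint spectrum of the commuting classes of the $X_j$ is thus the character of a semisimple representation into $\mathrm{SL}_2(\mathbb C)$.

By (7) this character is bounded. The representation then has bounded image: use Burnside's theorem if it is irreducible, and diagonalize it otherwise. So it is conjugate into $\mathrm{SU}_2$, and since it kills $I$ it belongs to $M$. Consequently $\|\mathrm{Op}(\chi)\|\to0$ for every smooth $\chi$ vanishing near $M$.

Take such a $\chi$ equal to $1$ near $\mathrm{supp}F$. Lemma 2.1 gives $\mathrm{Op}(F)(1-\mathrm{Op}(\chi))\equiv0$, and the second factor has a bounded inverse for large $r$. ∎

Let $\pi$ be the nearest-point projection of a small tubular neighborhood onto $M$. Let $\chi$ be a cutoff supported in this neighborhood and equal to $1$ near $M$. For $f\in C^\infty(M)$ we define
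$$\tilde f=\chi\cdot(f\circ\pi),\qquad Q(f)=\mathrm{Op}(\tilde f).$$

**Lemma 2.4.** *There are continuous linear maps $\mathcal D_j:C^\infty(\mathbb R^m)\to C^\infty(M)$, with $\mathcal D_0F=F|_M$, such that $\mathrm{Op}(F)\sim\sum\hbar^jQ(\mathcal D_jF)$. If $F$ vanishes near a point of $M$, so does $\mathcal D_jF$.*

**Proof.** By transversality, the components of $y-\pi(y)$ are combinations of the $P_l$ with smooth coefficients. Integrating $dF$ along the segment from $\pi(y)$ to $y$ gives
$$F=\widetilde{F|_M}+\sum_lP_l\,H_l(F)+(1-\chi)F.$$
The maps $H_l$ are continuous and linear, and $H_l(F)$ vanishes near a point of $M$ when $F$ does. The last term is negligible by Lemma 2.3.

By (5) and Lemma 2.2, $\mathrm{Op}(P_l)$ has a polynomial expansion starting at order $\hbar$. Applying Lemma 2.1 to $\mathrm{Op}(P_l)\mathrm{Op}(H)$, we find that $\mathrm{Op}(P_lH)\sim\sum_{j\ge1}\hbar^j\mathrm{Op}(D_{lj}H)$ for some differential operators $D_{lj}$. We substitute this in the formula above and iterate. ∎

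Lemmas 2.1, 2.3 and 2.4 give (Q1) and $Q(1)\equiv1$. They also show that $T^f\in\Psi$, with principal symbol $f|_M$.

To prove (Q3), consider the distributions $f\mapsto\mathrm{Tr}\,Q(f)/\dim V_r$. They form a bounded family. By (4), any limit point vanishes on $\{f,g\}$ for polynomial $f,g$, hence for all smooth $f,g$ by density. Since $M$ is connected, such a distribution is a multiple of the Liouville measure. Its value on $1$ determines the multiple, and (1) gives (Q3). For closed surfaces this kind of trace asymptotics goes back to [MN]. In particular, (2) is now available.

### 2.3 First order of the symbol

By (4) and (5), the identity
$$\mathrm{Op}(F)\circ\mathrm{Op}(G)=\mathrm{Op}(FG)+O(\hbar^2)\tag{8}$$
holds for polynomials. By (2), it is equivalent to the vanishing of $B_1(F,G)+B_1(G,F)$ on $M$, so it holds for all smooth $F,G$. Since $\tilde f\tilde g=\widetilde{fg}$ near $M$, the operator $C_1$ is antisymmetric. Then (4) and density give $C_1=\frac1{2i}\{\cdot,\cdot\}$.

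Inserting Lemma 2.4 in (8) shows that $\mathcal D_1$ satisfies the Leibniz rule. So it is a real vector field $\mathbf v$ along $M$. By (5), $\mathbf v$ kills the polynomials vanishing on $X$, and
$$T^f=Q(f+\hbar\,\mathbf vf)+O(\hbar^2)\qquad(f\in\mathcal O).\tag{9}$$

If the data are unshifted, $\mathbf v$ also kills $I$ by Lemma 2.2, so it is tangent to $M$. But $\mathbf v\tilde f=0$ for all $f$, by the definition of $Q$. Hence $\mathbf v=0$. Now (4) and (9) give (Q2) with $\omega_1=0$, first for polynomials and then by density.

In the shifted case, (9) applied to $f_{\mu_i}$ shows that $\mathbf v$ moves the weights with velocity $b$. Choose a smooth family of diffeomorphisms $\iota_s:M\to\mathcal M(\Sigma,t+sb)$ with $\iota_0=\mathrm{id}$ and initial velocity $\mathbf v$. Then (9) reads $T^f=Q(\iota_\hbar^*f)+O(\hbar^2)$. The spaces $\mathcal M(\Sigma,t+sb)$ are symplectic leaves, so (4) gives (Q2) with $\omega_1=\frac d{ds}\iota_s^*\omega|_{s=0}$. This proves Proposition 1.5. ∎

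## 3 Local models for a quantization

In this section and the next, $Q$ and $Q'$ are arbitrary quantizations of $(M,\omega)$.

The *support* of $S\in\Psi$ is the closure of the union of the supports of the coefficients of its symbol. We write $\Psi_c(O)$ for the elements supported in a compact subset of the open set $O$. By (Q1), symbols form a sheaf of algebras $\mathcal A$ on $M$. If $u\in\mathcal A(O)$ and $S\in\Psi_c(O)$, the product $uS\in\Psi_c(O)$ is defined up to $\equiv$.

### 3.1 Functions of operators

**Lemma 3.1.** *Let $Y=(Y_1,\dots,Y_l)$ be Hermitian elements of $\Psi$ with principal symbols $y$, and let $F$ be smooth. Then $F(Y)=\int\hat F(\xi)e^{i\xi\cdot Y}d\xi$ belongs to $\Psi$ and has principal symbol $F(y)$. Its subprincipal symbol vanishes if those of the $Y_i$ do.*

**Proof.** As in Section 2.1, we may assume that $F$ has compact support. Solve $\partial_su=i(\xi\cdot Y)\star u$, $u(0)=1$, for a symbol $u=\sum\hbar^ju_j$. We have $u_0=e^{is\xi\cdot y}$, and each $u_j$ is obtained from the earlier ones by one integration. Since the $C_j$ are continuous, all $C^k$-norms of $u_j$ grow polynomially in $\xi$.

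By the Banach–Steinhaus theorem, the remainder of order $\ell$ in the expansion of $Y_iQ(g)$ is at most $C\hbar^\ell\|g\|_{C^k}$, for some $C$ and $k$ depending on $\ell$. Duhamel's formula then gives $e^{i\xi\cdot Y}\sim\sum\hbar^jQ(u_j(1))$, with remainders polynomial in $\xi$. We integrate against $\hat F$. For the last claim, note that $u_1=0$ because $\{\xi\cdot y,u_0\}=0$. ∎

**Lemma 3.2.** *Let $N\in\Psi$ be Hermitian with principal symbol $q$. If $S\in\Psi$ is supported in $\{q>s\}$, then $S\,1_{(-\infty,s]}(N)\equiv0$. If it is supported in $\{q<s\}$, then $S\,1_{[s,\infty)}(N)\equiv0$.*

**Proof.** Let $P=1_{(-\infty,s]}(N)$. Choose $g\ge0$, with support disjoint from that of $S$, such that $q+g>s+\delta$ on $M$ for some $\delta>0$. Taking the square root of $q+g-s-\delta$ shows that $\tilde N=N+Q(g)\ge s+\delta/2$ for large $r$. Now
$$\tilde N(SP)-(SP)N\equiv[N,S]P=\hbar S_1P,$$
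where $S_1\in\Psi$ is supported in the support of $S$. The spectra of $\tilde N$ and of $N$ on the range of $P$ are separated by $\delta/2$. Hence $\|SP\|\le2\delta^{-1}\hbar\|S_1P\|+O(\hbar^\infty)$, and we iterate. For the second claim, replace $N$ by $-N$. ∎

### 3.2 Ladder operators

Take Darboux coordinates $(x_j,y_j)$ on a ball $\{q<4\varepsilon\}$, where $q=\frac12\sum(x_j^2+y_j^2)$. We first correct them into real symbols with canonical commutation relations.

Write the coordinates as $w_1,\dots,w_{2d}$. Suppose that real symbols $X_j$, with leading terms $w_j$, satisfy
$$\tfrac i\hbar[X_j,X_k]=\{w_j,w_k\}+\hbar^\ell s_{jk}+O(\hbar^{\ell+1}),\qquad \ell\ge1.$$
The Jacobi identity says that $(s_{jk})$ is a closed $2$-form in the constant frame $\{w_j,\cdot\}$. By the Poincaré lemma, $s_{jk}=\{w_k,v_j\}-\{w_j,v_k\}$ for some real functions $v_j$. Replacing $X_j$ by $X_j+\hbar^\ell v_j$ removes the error at order $\ell$, and we continue by induction.

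After a cutoff we obtain $a_1,\dots,a_d\in\Psi$, supported in the ball. On $\{q<3\varepsilon\}$ they have principal symbols $(x_j-iy_j)/\sqrt2$ and satisfy $[a_i,a_j^*]=\hbar\delta_{ij}$ and $[a_i,a_j]=0$. Put
$$N=\sum a_j^*a_j+Q(g),$$
where $g\ge0$ vanishes on $\{q\le2\varepsilon\}$ and equals $3\varepsilon$ outside $\{q<3\varepsilon\}$. The principal symbol of $N$ is $q$ on $\{q\le2\varepsilon\}$ and is at least $2\varepsilon$ elsewhere.

By Lemma 3.2, the commutation relations above, together with
$$N=\sum a_j^*a_j,\qquad[N,a_j]=-\hbar a_j,\qquad[N,a_j^*]=\hbar a_j^*,$$
hold up to $O(\hbar^\infty)$ on the spectral subspace $N\le\frac32\varepsilon$. Let $\delta=O(\hbar^\infty)$ be a positive bound for all the errors.

Let $v$ be a unit eigenvector of $N$ with eigenvalue $\lambda\le\frac32\varepsilon$. Then
$$\Big|\sum\|a_jv\|^2-\lambda\Big|\le\delta,\qquad\|(N-\lambda+\hbar)a_jv\|\le\delta.$$
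So $\lambda\ge-\delta$. If $\lambda>\sqrt\delta$, some $a_jv$ has norm at least a constant times $\delta^{1/4}$, so $N$ has an eigenvalue within $O(\delta^{3/4})$ of $\lambda-\hbar$. After $O(1/\hbar)$ such steps we reach $[-\delta,\sqrt\delta]$. Therefore $\lambda\in\hbar\mathbb N+O(\hbar^\infty)$.

Let $P_k$ be the spectral projector of the cluster near $\hbar k$. Put $P_{-1}=0$ and $k_*=\lfloor\varepsilon/\hbar\rfloor$. The gaps between clusters are at least $\hbar/2$. Hence, uniformly for $0\le k\le k_*+1$,
$$\begin{gathered}\sum a_j^*a_jP_k\equiv\hbar kP_k,\qquad a_jP_k\equiv P_{k-1}a_jP_k,\qquad a_j^*P_k\equiv P_{k+1}a_j^*P_k,\\ [a_i,a_j]P_k\equiv0,\qquad[a_i,a_j^*]P_k\equiv\hbar\delta_{ij}P_k.\end{gathered}\tag{10}$$
We call a system $(a_j,P_k)$ satisfying (10) a *ladder*. The Bargmann–Fock representation, tensored with any Hilbert space, is also a ladder. In the next lemma all estimates are uniform in $k\le k_*$, and maps defined on the range of $P_k$ are extended by zero.

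**Lemma 3.3.** *Let $(a_j,P_k)$ and $(a_j',P_k')$ be two ladders.*

*1) Let $S_k:\mathrm{Im}P_k\to\mathrm{Im}P_k'$ be uniformly bounded maps with $a_j'S_k\equiv S_{k-1}a_j$. If $S_0=0$, then $S_k\equiv0$.*

*2) Any unitary map $W_0:\mathrm{Im}P_0\to\mathrm{Im}P_0'$ extends to maps $W_k:\mathrm{Im}P_k\to\mathrm{Im}P_k'$ such that*
$$a_j'W_k\equiv W_{k-1}a_j,\qquad a_j'^*W_{k-1}\equiv W_ka_j^*,\qquad W_k^*W_k\equiv P_k,\qquad W_kW_k^*\equiv P_k'.$$

**Proof.** For $Z:\mathrm{Im}P_{k-1}\to\mathrm{Im}P'_{k-1}$ put
$$\mathcal R_k(Z)=\frac1{\hbar k}\sum_jP_k'a_j'^*Za_jP_k.$$
The column operator $(a_jP_k)_j$ has squared norm $\hbar k+O(\hbar^\infty)$ at most, and likewise for the primed one. So $\|\mathcal R_k\|\le1+O(\hbar^\infty)$. The essential point is that errors therefore only add up along the $O(1/\hbar)$ steps of an induction on $k$.

In 1), we have $S_k\equiv\frac1{\hbar k}\sum P_k'a_j'^*a_j'S_k\equiv\mathcal R_k(S_{k-1})$, and the claim follows.

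For 2), define $W_k=\mathcal R_k(W_{k-1})$ and $W_{-1}=0$. These maps are uniformly bounded. Let $Z_k=P_{k-1}'(a_i'W_k-W_{k-1}a_i)P_k$, so that $Z_0=0$. Commuting $a_i'$ past $a_j'^*$ gives
$$a_i'W_k\equiv\frac1kW_{k-1}a_i+\frac1{\hbar k}\sum_ja_j'^*\,(W_{k-2}a_i+Z_{k-1})\,a_jP_k.$$
After commuting $a_i$ with $a_j$, the terms containing $W_{k-2}$ sum to $\frac{k-1}kW_{k-1}a_i$. Thus
$$Z_k\equiv\frac1{\hbar k}\sum_jP'_{k-1}a_j'^*Z_{k-1}a_jP_k.$$
The same norm estimate gives $\|Z_k\|\le(1+O(\hbar^\infty))\|Z_{k-1}\|+O(\hbar^\infty)$. Hence $Z_k\equiv0$, which is the first relation.

The $W_k^*$ satisfy the same recursion with the two ladders exchanged, which gives the second relation. The last two follow by applying 1) to $W_k^*W_k-P_k$ and to $W_kW_k^*-P_k'$. ∎

Let $\nu$ be the rank of $P_0$. Comparing our ladder with the Fock space tensored by $\mathrm{Im}P_0$, we see that $\sum_{k\le k_*}P_k$ has rank $\nu\binom{k_*+d}d$. On the other hand, by Lemma 3.1 and (Q3), this rank is asymptotic to
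$$(2\pi\hbar)^{-d}\,\mathrm{Vol}\{q\le\varepsilon\}=\frac{(\varepsilon/\hbar)^d}{d!}.$$
Therefore **$P_0$ has rank one** for large $r$.

### 3.3 Local equivalence

**Lemma 3.4.** *Let $O$ be a connected open set, and let $Z$ be a bounded family with $[Z,S]\equiv0$ for all $S\in\Psi_c(O)$. Then there are scalars $\lambda_r$ such that $ZS\equiv\lambda S$ for all $S\in\Psi_c(O)$.*

**Proof.** Build a ladder on a ball inside $O$. The operators $a_j$ and $N-3\varepsilon$ lie in $\Psi_c(O)$, so $Z$ commutes with them up to $\equiv$. Because of the spectral gaps, $[Z,P_k]\equiv0$ uniformly in $k\le k_*$.

Since $P_0$ has rank one, $P_0ZP_0=\lambda P_0$ for some scalar $\lambda$. Lemma 3.3.1, applied to $P_k(Z-\lambda)P_k$, gives $ZP_k\equiv\lambda P_k$. By Lemma 3.2, $ZS\equiv\lambda S$ for $S\in\Psi_c(\{q<\varepsilon\})$. The scalars attached to overlapping balls agree up to $\equiv$, by (2). We conclude with a partition of unity. ∎

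**Proposition 3.5.** *Every point of $M$ has a neighborhood $B$ and a bounded family $W:\mathcal H_r\to\mathcal H_r'$ with the following properties.*

*1) $W^*WS\equiv S$ for $S\in\Psi_c(B)$, and $WW^*S'\equiv S'$ for $S'\in\Psi_c'(B)$.*

*2) $S\mapsto WSW^*$ induces an isomorphism of sheaves of $*$-algebras $\phi:\mathcal A|_B\to\mathcal A'|_B$, which is the identity on principal symbols.*

**Proof.** Build ladders for $Q$ and $Q'$ from the same Darboux coordinates. Both $P_0$ and $P_0'$ have rank one, so Lemma 3.3 applies. Put $W=\sum_{k\le k_*}W_k$ and $B=\{q<\varepsilon\}$. Then 1) follows from Lemma 3.2.

Let $S\in\Psi$ be supported in $\{q<\varepsilon_0\}$, with principal symbol $f$, and let $\varepsilon_0<\varepsilon_1<\varepsilon$. Choose a smooth function $\chi$ equal to $1$ on $(-\infty,\varepsilon_0]$ and supported in $(-\infty,\varepsilon_1)$. Let $X_1,\dots,X_{2d}$ be the Hermitian combinations of the $a_j$ and $a_j^*$ with principal symbols $w_j$. Put
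$$Y_0=\chi(N),\qquad Y_j=\chi(N)X_j\chi(N),$$
and define $Y'$ in the same way. Lemma 3.3 gives $WY_j\equiv Y_j'W$. By Duhamel's formula, $WF(Y)\equiv F(Y')W$ for every smooth $F$.

The principal symbol of $Y$ is $y=(\chi(q),\chi(q)^2w)$. So $f=F(y)$ for
$$F(y_0,\dots,y_{2d})=\psi(y_0)\,f(y_1/y_0^2,\dots,y_{2d}/y_0^2),$$
where $\psi\in C_c^\infty(0,2)$ and $\psi(1)=1$. Since $F(0)=0$, the operator $F(Y)$ lives on the spectral subspace of $N$ given by $\mathrm{supp}\,\chi$, and similarly for $F(Y')$. By Lemma 3.2 both are supported in $\{q<\varepsilon_1\}$, and $WF(Y)W^*\equiv F(Y')$.

Thus $S=F(Y)+\hbar S_1$, with $S_1\in\Psi$ supported in $\{q<\varepsilon_1\}$. We repeat the argument along a sequence $\varepsilon_1<\varepsilon_2<\cdots$ whose limit is less than $\varepsilon$. This shows that $WSW^*\in\Psi_c'(B)$, with principal symbol $f$.

By symmetry and 1), we obtain a $*$-isomorphism from $\Psi_c(B)$ to $\Psi_c'(B)$ modulo $\equiv$. A point lies outside the support of $S$ exactly when $GS\equiv0$ for some $G\in\Psi_c(B)$ whose principal symbol is nonzero there. So the isomorphism preserves supports, and it extends to the sheaves. ∎

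## 4 Gluing the local models

We now prove Theorem 1.6. Choose a finite cover $(O_\alpha)$ of $M$ whose nonempty intersections are contractible, with maps $W_\alpha$ and $\phi_\alpha$ as in Proposition 3.5. We write $O_{\alpha\beta}=O_\alpha\cap O_\beta$, and $\delta$ for the Čech coboundary.

### 4.1 The transition cocycle

Write $\phi_\alpha(f)=f+\hbar Z_\alpha f+O(\hbar^2)$. Both products have the same $C_1$, so $Z_\alpha$ is a real derivation, that is, a vector field. Comparing commutators by (Q2) gives
$$d(\iota_{Z_\alpha}\omega)=\mathcal L_{Z_\alpha}\omega=\omega_1'-\omega_1.\tag{11}$$

On $O_{\alpha\beta}$, the automorphism $\phi_\alpha^{-1}\phi_\beta$ is conjugation by a unitary symbol $u_{\alpha\beta}$. Indeed, suppose a $*$-automorphism equals $\mathrm{id}+\hbar^kZ+\cdots$ with $k\geq1$. Then $Z$ is a real vector field preserving the Poisson bracket, so $Z=\{a,\cdot\}$ on a contractible set. Conjugation by a unitary symbol with leading part $e^{i\hbar^{k-1}a}$ removes $Z$, and we continue by induction on $k$.

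Let $e^{ia_{\alpha\beta}}$ be the principal symbol of $u_{\alpha\beta}$. Then
$$Z_\beta-Z_\alpha=\{a_{\alpha\beta},\cdot\}.\tag{12}$$

Take a connected open set $O'$, relatively compact in $O_{\alpha\beta}$. Let $\tilde u\in\Psi_c(O_{\alpha\beta})$ have symbol $u_{\alpha\beta}$ near $\overline{O'}$. The relations $W_\alpha S\equiv\phi_\alpha(S)W_\alpha$ show that $\tilde u^*W_\alpha^*W_\beta$ commutes with $\Psi_c(O')$. By Lemma 3.4 it acts there as a scalar, which does not depend on $O'$ up to $\equiv$. Hence
$$W_\beta S\equiv\lambda_{\alpha\beta}\,W_\alpha(u_{\alpha\beta}S)\qquad\text{for }S\in\Psi_c(O_{\alpha\beta}).\tag{13}$$
Comparing norms, we may take $|\lambda_{\alpha\beta}|=1$. These scalars are arbitrary sequences in $r$, and need not have an asymptotic expansion.

On a triple intersection, $\nu_{\alpha\beta\gamma}=u_{\alpha\gamma}^{-1}u_{\alpha\beta}u_{\beta\gamma}$ is central, so it is a series with constant coefficients. By (13), it is the asymptotic expansion of $(\delta\lambda)_{\alpha\beta\gamma}^{-1}$. A coboundary pairs trivially with cycles. Therefore, multiplicatively,
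$$\langle\nu,z\rangle=1\ \text{ in }\mathbb C[[\hbar]],\quad\text{for every integral $2$-cycle $z$ of the nerve.}\tag{14}$$

By (11) and (12), the constant cocycle $\delta a$ represents $\pm[\omega_1'-\omega_1]$. The leading term of $\nu$ is $e^{i\delta a}$. So (14) gives $\langle\delta a,z\rangle\in2\pi\mathbb Z$, which proves part 1).

### 4.2 Construction of the unitary map

Assume now that $[\delta a]=0$. We may multiply $u_{\alpha\beta}$ by unitary constants, changing $\lambda_{\alpha\beta}$ accordingly, so we arrange that $\delta a=0$. A partition of unity then gives $a_{\alpha\beta}=a_\alpha-a_\beta$. Choose unitary symbols $v_\alpha$ with principal part $e^{ia_\alpha}$. Then $v_\alpha^{-1}u_{\alpha\beta}v_\beta=1+O(\hbar)$.

Suppose that after such changes $u_{\alpha\beta}=1+i\hbar^ka_{\alpha\beta}^{(k)}+\cdots$, with $k\ge1$. Then $\delta a^{(k)}$ is a constant real cocycle. By (14) it vanishes on all cycles, so its class is zero. The same step, with $v_\alpha=\exp_\star(i\hbar^ka_\alpha^{(k)})$, gains one order.

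In the limit we obtain unitary symbols $v_\alpha\in\mathcal A(O_\alpha)$ such that each $v_\alpha^{-1}u_{\alpha\beta}v_\beta$ is a constant series. Absorbing a Borel sum of this series into $\lambda_{\alpha\beta}$, we rewrite (13) as
$$W_\beta(v_\beta S)\equiv\lambda_{\alpha\beta}W_\alpha(v_\alpha S),\qquad\text{with }\delta\lambda\equiv1.$$

The coboundary on $U(1)$-valued $1$-cochains is a homomorphism of compact tori. Hence $\lambda$ is within $O(\hbar^\infty)$ of its kernel. Since $H^1(M,U(1))=0$, we get $\lambda_{\alpha\beta}\equiv\lambda_\alpha/\lambda_\beta$ for some sequences $\lambda_\alpha\in U(1)$.

The isomorphisms $\phi_\alpha\circ\mathrm{Ad}\,v_\alpha$ agree on overlaps, and define a global isomorphism $\Phi:\mathcal A\to\mathcal A'$. Let $(\chi_\alpha)$ be a partition of unity subordinate to the cover, and put
$$U=\sum_\alpha\lambda_\alpha W_\alpha\big(v_\alpha Q(\chi_\alpha)\big).$$
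For $S_1\in\Psi_c(O_\beta)$ we have $US_1\equiv\lambda_\beta W_\beta(v_\beta S_1)$. It follows that $USS_1\equiv\Phi(S)US_1$ for all $S\in\Psi$. Summing over $S_1=Q(\chi_\beta)$ gives
$$US\equiv\Phi(S)U.$$

Thus $U^*U$ commutes with $\Psi$, and $UU^*$ commutes with $\Psi'$. By Lemma 3.4 both are scalars up to $\equiv$. Since $\|US_1\|\equiv\|S_1\|$ and $\|U^*U\|=\|UU^*\|$, both scalars equal $1$. We replace $U$ by the unitary factor of its polar decomposition, which changes it by $O(\hbar^\infty)$. Then $U\Psi U^*=\Psi'$, and principal symbols are preserved.

Finally, write $\Phi(f)=f+\hbar Zf+\cdots$. If $\omega_1=\omega_1'$, then $Z$ is symplectic, as in (11). So $Z=\{a,\cdot\}$ for a real function $a$, because $H^1(M,\mathbb R)=0$. The unitary $e^{-iQ(a)}$ belongs to $\Psi$ by Lemma 3.1, and replacing $U$ by $Ue^{-iQ(a)}$ removes $Z$. This proves Theorem 1.6. ∎

## 5 Back to curve operators

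### 5.1 Smooth moduli spaces

**Proof of Theorem 1.2.** Let $Q$ and $\omega_1$ be given by Proposition 1.5. Choose a multiple $D'$ of $D$ such that $D'[\omega]/2\pi$ is integral. On each class of $R$ modulo $D'$, compare $Q$ with the Berezin–Toeplitz quantization by the powers of a bundle of curvature $D'\omega$. Theorem 1.6.1 and (3) show that
$$\tfrac1{2\pi}[r\omega+\omega_1]+\tfrac12c_1(K_M)\tag{15}$$
is integral for every $r\in R$. In particular $D[\omega]/2\pi$ is integral.

Since $h^{2,0}(M)=0$, there are holomorphic line bundles $L,L'$ such that $L_r=L^k\otimes L'$ has Chern class (15). The $\partial\bar\partial$-lemma provides a metric on $L$ with $i\Theta(L)=D\omega$. In the unshifted case it also provides a metric on $L'$ with $i\Theta(L')=r_0\omega+\frac i2\Theta(K_M)$.

By (3) we have $[\omega_1']=[\omega_1]$, and $\omega_1'=\omega_1=0$ in the unshifted case. As $M$ is simply connected, Theorem 1.6.2 gives the maps $U_r$. The symbols of curve operators are then read from Proposition 1.5. ∎

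### 5.2 Arbitrary surfaces

**Proof of Theorem 1.3.** Give the three new points the colors
$$\lfloor r/2\rfloor,\qquad\lfloor r/2\rfloor,\qquad2\lfloor r/4\rfloor+1.$$
On each class of $r$ modulo $4$ these are regular data of type (a). Let $\hat V_r$ be the corresponding TQFT space. Theorem 1.2 identifies it with $H^0(\hat M,L_r)$, and we let $\mathsf T^\gamma$ be the image of the curve operator of $\gamma$.

Let $C$ bound a disc containing the three points. For large $r$ their colors form an admissible triple, so the sphere with these three points has a one-dimensional space. By (T2), the summand of $\hat V_r$ in which $C$ has color $1$ is therefore the space $V_r(\hat\Sigma)$ of the unmarked surface. This gives $J$ when $n=0$.

When $n>0$, we cut further along the doubling curves:
$$V_r(\hat\Sigma)=\bigoplus_{\hat c}V_r(\Sigma,\hat c)\otimes V_r(\bar\Sigma,\hat c).$$
The two factors have the same dimension, and curves in $\Sigma^\circ$ act on the first. Tensoring with a unit vector of the second factor defines $J$. ∎

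For a closed surface, the image of $J$ is exactly the lowest eigenspace of the Toeplitz operator $\mathsf T^C$. By Lemma 3.2 it is localized on $\{\rho(C)=1\}$. Three traceless elements of $\mathrm{SU}_2$ with product $1$ are unique up to conjugation, and have centralizer $\pm1$. So this locus is $\mathrm{Hom}(\pi_1\Sigma,\mathrm{SU}_2)$, and $f_\gamma$ restricts there to the usual trace function.

### 5.3 Matrix coefficients

**Proof of Theorem 1.4.** Choose a smooth increasing function $\psi$ with $\psi(-2\cos\pi\tau)=\tau$ on $[\eta/4,1-\eta/4]$, and put $\hat h_e=\psi(T^{C_e})$. Let $\Omega=h^{-1}((\eta/2,1-\eta/2)^E)$. By Lemma 3.1, $\hat h_e\in\Psi$ has symbol $h_e+O(\hbar^2)$ on $\Omega$. Also $\hat h_e\varphi_c=(c_e/r)\varphi_c$ when $c_e/r\in[\eta/4,1-\eta/4]$.

By (T3), $T^\gamma$ has only finitely many nonzero diagonals. Likewise $f_\gamma$ has finitely many Fourier components under the twist flows. Given $k$, choose a polynomial $p$ equal to $1$ at $k$ and to $0$ at all the other indices that occur. Put
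$$T_k^\gamma=p\big(\hbar^{-1}\mathrm{ad}\,\hat h\big)\,T^\gamma\in\Psi.$$
For $c/r\in[\eta/3,1-\eta/3]^E$ and large $r$, we have
$$T_k^\gamma\varphi_c=\langle T^\gamma\varphi_c,\varphi_{c+k}\rangle\,\varphi_{c+k}.$$
Since $\omega_1=0$, the operator $\hbar^{-1}\mathrm{ad}\,\hat h_e$ acts on symbols over $\Omega$ as $-i\{h_e,\cdot\}+O(\hbar^2)$. So the symbol of $T_k^\gamma$ on $\Omega$ is the $k$-th Fourier component of $f_\gamma$, up to $O(\hbar^2)$.

Let $k_i=s_i-s_{i-1}$ and $S=T_{k_l}^{\gamma_l}\cdots T_{k_1}^{\gamma_1}$. On the basis vectors with $c/r\in[\eta/2,1-\eta/2]^E$, the operator $S$ is diagonal, and its eigenvalues are the products in the theorem. Thus $[\hat h_e,S]\chi(\hat h)=0$ for every cutoff $\chi$ in that box. The symbol of $S$ therefore commutes with those of the $\hat h_e$ on $\Omega$, and its principal part is invariant under the twist flows.

On $\Omega$ these flows define a Hamiltonian action of a torus of half dimension. The fibres of $h$ are single orbits, because a representation of a pair of pants is determined up to conjugation by its boundary traces. By the local normal form of such actions and Schwarz's theorem [Sc], an invariant smooth function is a smooth function of $h$, including at the boundary of $\mathcal U$.

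So, on a slightly smaller box, the principal symbol of $S$ is $G_0(h)$ with $G_0$ smooth. We repeat the argument with $(S-G_0(\hat h))/\hbar$, and so on, on boxes that all contain a fixed neighborhood of $[\eta,1-\eta]^E$. Over this neighborhood, $S$ has the same symbol as $\sum\hbar^jG_j(\hat h)$. By Lemma 3.2, an element of $\Psi$ whose symbol vanishes there is uniformly negligible on the $\varphi_c$ with $c/r\in[\eta,1-\eta]^E$. This proves the expansion.

Finally, by Lemma 3.1, $G_0+\hbar G_1$ is the symbol of $S$ modulo $\hbar^2$. In action-angle coordinates, (Q2) gives
$$a(\tau)e^{ik\cdot\theta}\star b(\tau)e^{ik'\cdot\theta}=a\big(\tau+\tfrac\hbar2k'\big)\,b\big(\tau-\tfrac\hbar2k\big)\,e^{i(k+k')\cdot\theta}+O(\hbar^2).$$
In the product $S$, the $i$-th factor is thus shifted by
$$\frac\hbar2\Big(\sum_{j<i}k_j-\sum_{j>i}k_j\Big)=\hbar\,\frac{s_{i-1}+s_i}2,$$
which is the stated formula. ∎

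## References

[AG] J. E. Andersen, N. L. Gammelgaard, *Hitchin's projectively flat connection, Toeplitz operators and the asymptotic expansion of TQFT curve operators*, arXiv:0903.4091.

[An] R. F. V. Anderson, *The Weyl functional calculus*, J. Funct. Anal. 4 (1969).

[BHMV] C. Blanchet, N. Habegger, G. Masbaum, P. Vogel, *Topological quantum field theories derived from the Kauffman bracket*, Topology 34 (1995).

[Bi] O. Biquard, *Fibrés paraboliques stables et connexions singulières plates*, Bull. Soc. Math. France 119 (1991).

[BMS] M. Bordemann, E. Meinrenken, M. Schlichenmaier, *Toeplitz quantization of Kähler manifolds and $gl(N)$, $N\to\infty$ limits*, Comm. Math. Phys. 165 (1994).

[BR] I. Biswas, N. Raghavendra, *Determinants of parabolic bundles on Riemann surfaces*, Proc. Indian Acad. Sci. 103 (1993).

[Bu] D. Bullock, *Rings of $SL_2(\mathbb C)$-characters and the Kauffman bracket skein module*, Comment. Math. Helv. 72 (1997).

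[C06] L. Charles, *Symbolic calculus for Toeplitz operators with half-forms*, arXiv:math/0602167.

[C14] L. Charles, *Subprincipal symbol for Toeplitz operators*, arXiv:1410.2066.

[CM] L. Charles, J. Marché, *Knot state asymptotics I*, arXiv:1107.1645.

[D12] R. Detcherry, *Asymptotic formulas for curve operators in TQFT*, arXiv:1206.0887.

[D14] R. Detcherry, *Geometric quantization and semi-classical limits of pairings of TQFT vectors*, arXiv:1412.4333.

[De] P. Deligne, *Déformations de l'algèbre des fonctions d'une variété symplectique*, Selecta Math. 1 (1995).

[DS] R. Detcherry, R. Santharoubane, *An embedding of skein algebras of surfaces into quantum tori from Dehn–Thurston coordinates*, arXiv:2205.03291.

[F] B. Fedosov, *Deformation quantization and index theory*, Akademie Verlag, 1996.

[G] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).

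[H] H. Horton, *A symplectic instanton homology via traceless character varieties*, preprint, 2016.

[IKP] L. Ioos, D. Kazhdan, L. Polterovich, *Almost representations of algebras and quantization*, arXiv:2005.11693.

[JW] L. Jeffrey, J. Weitsman, *Bohr–Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula*, Comm. Math. Phys. 150 (1992).

[MN] J. Marché, M. Narimannejad, *Some asymptotics of topological quantum field theory via skein theory*, Duke Math. J. 141 (2008).

[MP] J. Marché, T. Paul, *Toeplitz operators in TQFT via skein theory*, arXiv:1108.0629.

[MS] V. Mehta, C. S. Seshadri, *Moduli of vector bundles on curves with parabolic structures*, Math. Ann. 248 (1980).

[P] T. Paul, *Symbolic calculus for singular curve operators*, arXiv:2005.04152.

[PS] J. Przytycki, A. Sikora, *On skein algebras and $Sl_2(\mathbb C)$-character varieties*, Topology 39 (2000).

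[RT] N. Reshetikhin, V. Turaev, *Invariants of 3-manifolds via link polynomials and quantum groups*, Invent. Math. 103 (1991).

[Sc] G. Schwarz, *Smooth functions invariant under the action of a compact Lie group*, Topology 14 (1975).

[Se] J.-P. Serre, *On the fundamental group of a unirational variety*, J. London Math. Soc. 34 (1959).

[T91] V. Turaev, *Skein quantization of Poisson algebras of loops on surfaces*, Ann. Sci. École Norm. Sup. 24 (1991).

[T94] V. Turaev, *Quantum invariants of knots and 3-manifolds*, de Gruyter, 1994.

[W] E. Witten, *Quantum field theory and the Jones polynomial*, Comm. Math. Phys. 121 (1989).
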